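\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\newtheorem*{corA}{Corollary \ref{cor:functions}}
\newtheorem*{corB}{Corollary \ref{cor:spectrum}}
\newtheorem*{corC}{Corollary \ref{cor:morse}}
\newtheorem*{corD}{Corollary \ref{cor:contracting}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Fr}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{Div}

\begin{document}

\title{The divergence spectrum of finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the real numbers $\alpha\ge1$ for which $r^\alpha$ is the divergence of a finitely presented group. They include all computable $\alpha\ge1$, so there is no gap between linear and quadratic divergence. More generally, $rF(r)$ is the divergence of a finitely presented group for every computable non-decreasing function $F$ that either is at most linear or lies between $\log\log r$ and an exponential. The construction also gives a finitely presented group that contains a Morse element but is neither virtually cyclic nor acylindrically hyperbolic.
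\end{abstract}

\maketitle

\section{Introduction}

The divergence of a group records how long a path must be if it is to join two points at distance $r$ from the identity while avoiding a ball of radius proportional to $r$. Gersten \cite{Ge} introduced it as a quasi-isometry invariant. For a one-ended finitely presented group it is at least linear and at most exponential \cite[Lemma~6.15]{Si}. This paper is about the functions that occur in between.

Polynomials of every degree occur \cite{Ge,Ma,BD}. Brady and Tran \cite{BT} realized $r^{m-1}f(r)$, where $m\geq3$ and $f$ is a monotone length function of a cyclic subgroup of a finitely presented group. This gives $r^\alpha$ for a dense set of $\alpha\in[2,\infty)$, and they later obtained such exponents for subgroups of CAT(0) groups \cite{BT2}. All these functions are at least quadratic and at most polynomial. Barely superlinear divergence \cite{OOS} and superpolynomial, subexponential divergence \cite{GS} are known for infinitely presented groups. Our Main Theorem realizes both kinds of behavior, with prescribed functions, in finitely presented groups.

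\begin{corA}
Let $F\colon\N\to\N$ be computable, non-decreasing and at most exponential. If $F(r)=O(r)$ or $\log\log r=O(F(r))$, then some one-ended finitely presented group has divergence $rF(r)$. In particular, $r\log\log\log r$, $r\log r$, $r^{3/2}$, $r^{\log r}$ and $e^{\sqrt r}$ all occur.
\end{corA}

For power functions we obtain a complete answer. Call a real number $\alpha$ \emph{approximable} if an algorithm can find it to within $1/n$ when it is allowed to revise its answer $2^{2^{O(n)}}$ times (Definition~\ref{def:approx}). Computable reals are approximable, and so are limits of computable monotone sequences of rationals. The next statement may be compared with the description of exponents of Dehn functions by Sapir, Birget and Rips \cite{SBR}.

\begin{corB}
Let $\alpha\ge1$. There is a finitely presented group with divergence $r^\alpha$ if and only if $\alpha$ is approximable.
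\end{corB}

Acylindrically hyperbolic groups contain Morse elements. There are infinitely presented groups, other than virtually cyclic ones, for which the converse fails \cite{OOS,AZ}. The finitely presented case is listed as open in \cite[Section~5]{OTY}. Our subquadratic examples settle it.

\begin{corC}
There is a finitely presented group that contains a Morse element but is neither virtually cyclic nor acylindrically hyperbolic.
\end{corC}

Brady and Tran found Morse elements in finitely presented groups that are not contracting in the sense of \cite{ABD}. It turns out that contracting elements can be absent altogether.

\begin{corD}
There is a finitely presented acylindrically hyperbolic group with no contracting element.
\end{corD}

Several ingredients come from earlier work. The use of distorted cyclic subgroups is from \cite{BT}. So is the outline of the estimates, which goes back to Macura \cite{Ma}: push a geodesic off the ball for the upper bound, and cut a detour along walls for the lower bound. Central extensions of small cancellation groups were used to control asymptotic cones in \cite{OOS}. Osin and Ould Houcine \cite{OO} combined them with a center-preserving Higman embedding \cite{OH} to obtain a finitely presented group with cut points in some asymptotic cones but not in others. Our finite presentations come from Higman's rope trick \cite{Hi} and Ol'shanskii's undistorted embedding theorem \cite{Ol}. The new ingredient is a family of \emph{belts}. These are finite strings of central elements of a vertex group which a stable letter shifts along. The divergence is governed by the lengths of the belts and the word lengths of their elements.

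\section{Definitions and statement of the main results}

\begin{conv}
As in \cite{BT}, we write $f\preceq g$ if there are $A,B>0$ with $f(x)\le g(Ax)+Bx$ for all large $x$, and $f\sim g$ if $f\preceq g\preceq f$. A function $F$ on $\N=\{1,2,\dots\}$ is extended by $F(x)=F(\lfloor x\rfloor)$. The letters $C$ and $\eps$ denote positive constants that do not depend on $r$ and may change from line to line. Word length is written $|g|$, or $|g|_W$ when it is measured in a group $W$ with its own generators. The open ball and the sphere about the identity of a Cayley graph are $B(1,r)$ and $S(1,r)$.
\end{conv}

\begin{defn}[Group divergence]
Fix a Cayley graph of $G$ and $\rho\in(0,1]$. Let $\delta_\rho(r)$ be the supremum of the finite distances between points of $S(1,r)$ in the path metric of the complement of $B(1,\rho r)$. We say that $G$ \emph{has divergence} $f$, and write $\Div_G\sim f$, if $\delta_\rho\sim f$ for all sufficiently small $\rho$.
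\end{defn}

\begin{defn}[Geodesic divergence and Morse elements]
For a bi-infinite geodesic $\beta$, let $\Div_\beta(r)$ be the infimal length of a path from $\beta(-r)$ to $\beta(r)$ that avoids $B(\beta(0),r)$. An element $g$ is \emph{Morse} if $n\mapsto g^n$ is a quasi-geodesic and, for all $L$ and $A$, the $(L,A)$--quasi-geodesics with endpoints in $\langle g\rangle$ stay uniformly close to $\langle g\rangle$.
\end{defn}

\begin{defn}[Approximable functions and numbers]\label{def:approx}
A \emph{guessing procedure} for a sequence of rationals $(a_n)$ is a computable function $\Phi(n,s)$ with $\Phi(n,s)=a_n$ for all sufficiently large $s$. Its \emph{changes at $n$} are the $s$ with $\Phi(n,s+1)\ne\Phi(n,s)$. A function $F\colon\N\to\N$ is \emph{approximable} if it has a guessing procedure with at most $C^n$ changes at $n$. A real number $\alpha$ is \emph{approximable} if some sequence of rationals with $|a_n-\alpha|\le1/n$ has a guessing procedure with at most $2^{2^{Cn}}$ changes at $n$.
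\end{defn}

\begin{main}
Let $F\colon\N\to\N$ be non-decreasing, with $F(r)\le C^r$. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $F$ is approximable and $F(r)=O(r)$;
\item[(b)] $F$ is approximable and $r=O(F(r))$;
\item[(c)] $F$ is computable and $\log\log r=O(F(r))$.
\end{enumerate}
Then there are a one-ended finitely presented group $G$ and a periodic bi-infinite geodesic $\beta$ in a Cayley graph of $G$ such that
\[
\Div_G\ \sim\ \Div_\beta\ \sim\ rF(r).
\]
\end{main}

The groups are defined in Section~\ref{sec:groups}. Proposition~\ref{prop:upper} gives the upper bound and one-endedness, and Proposition~\ref{prop:lower} gives the lower bound. They are combined in Section~\ref{sec:geodesic}. We first derive the corollaries.

\begin{cor}\label{cor:functions}
Let $F\colon\N\to\N$ be computable, non-decreasing and at most exponential. If $F(r)=O(r)$ or $\log\log r=O(F(r))$, then some one-ended finitely presented group has divergence $rF(r)$. In particular, $r\log\log\log r$, $r\log r$, $r^{3/2}$, $r^{\log r}$ and $e^{\sqrt r}$ all occur.
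\end{cor}

\begin{proof}
Apply (a) or (c). For large $r$, each listed function is within a bounded factor of $rF(r)$ for such an $F$.
\end{proof}

\begin{cor}\label{cor:spectrum}
Let $\alpha\ge1$. There is a finitely presented group with divergence $r^\alpha$ if and only if $\alpha$ is approximable.
\end{cor}

\begin{proof}
Suppose that $\alpha$ is approximable, with sequence $(a_n)$ and integer constant $C$. For $r\ge2^C$ put $n=\lfloor(\log_2r)/C\rfloor$ and $F_0(r)=\lceil r^{a_n-1}\rceil$. For smaller $r$ put $F_0(r)=1$. Since $r^{1/n}\le4^C$, the function $F_0$ is within a bounded factor of $r^{\alpha-1}$. The guess for $F_0(r)$ changes at most $2^r$ times. Hence $F(r)=\max_{k\le r}F_0(k)$ is approximable, non-decreasing and within a bounded factor of $r^{\alpha-1}$. Apply (a) if $\alpha\le2$, and (b) otherwise.

Conversely, let $G$ be finitely presented with divergence $r^\alpha$. We may assume $\alpha>1$. Fix a small $\rho$ that is a power of $1/2$. Then $\eps r^\alpha\le\delta_\rho(r)\le Cr^\alpha$ for large $r$. So there are positive integers $d$ and $N$ such that, for every $n\geq1$ and $r=2^{dn}$, the number $\rho r$ is an integer, $\delta_\rho(r)\le r^N$, and
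\[
a_n=\frac{\lfloor\log_2\delta_\rho(r)\rfloor}{dn}
\]
is within $1/n$ of $\alpha$. Only paths of length at most $r^N$ starting on $S(1,r)$ matter for $\delta_\rho(r)$. Therefore $a_n$ can be computed from the list of words of length at most $3r^N$ that are trivial in $G$. Enumerate the trivial words. At each stage, compute $a_n$ as though the list were complete, and guess $0$ if the computation makes no sense. The list grows at most $C^{r^N}=2^{2^{O(n)}}$ times, and the last guess is correct.
\end{proof}

\begin{cor}\label{cor:morse}
There is a finitely presented group that contains a Morse element but is neither virtually cyclic nor acylindrically hyperbolic.
\end{cor}

\begin{proof}
Take the group $G$ of case (a) with $F(r)=\lceil\sqrt r\rceil$. It is one-ended, and $\beta$ is the axis of its stable letter $t$. By Proposition~\ref{prop:lower} and periodicity, every detour around a ball of radius $r$ centered on $\beta$ has length at least $\eps r^{3/2}$. So $\beta$ has completely superlinear divergence, and $t$ is Morse by \cite[Theorem~1.3]{ACGH}.

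In an acylindrically hyperbolic group, every infinite normal subgroup contains a loxodromic element, and such an element has virtually cyclic centralizer \cite[Sections~6 and~7]{Os}. The elements of $G$ with $t$--exponent sum zero form an infinite normal subgroup. The belt lengths $k_j$ of Definition~\ref{def:a} tend to infinity. By Lemma~\ref{lem:slide}, each element of this subgroup therefore commutes with $\sigma^{k_j/2}e_j$ for all large $j$. These elements generate an infinite torsion group, so the centralizer is not virtually cyclic.
\end{proof}

\begin{cor}\label{cor:contracting}
There is a finitely presented acylindrically hyperbolic group with no contracting element.
\end{cor}

\begin{proof}
Take the group $G$ of case (c) with $F(r)=\lceil\sqrt r\rceil$. It splits non-trivially as an amalgam over $\langle t\rangle$ (Definition~\ref{def:bc}). For the generator $b$ of Definition~\ref{def:beta}, Britton's lemma gives $\langle t\rangle\cap b\langle t\rangle b^{-1}=1$. An amalgam with this property is virtually cyclic or acylindrically hyperbolic \cite[Corollary~2.2]{MO}, and $G$ is one-ended.

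Let $\gamma$ be a quasi-geodesic edge path with $\gamma(0)=1$. Follow it outward from $\gamma(\pm r)$ until it meets $S(1,4r)$, and join the two points reached using Proposition~\ref{prop:upper}. This shows that $\gamma$ has divergence $O(r^{3/2})$. Contracting quasi-geodesics have at least quadratic divergence \cite[Proposition~5.3]{BT}, so $\gamma$ is not contracting.
\end{proof}

\begin{rem}
Every function in the Main Theorem of \cite{BT} is covered by (a) or (b). Indeed, for an element $g$ of a finitely presented group, $|g^k|$ can be guessed from above with $O(k)$ changes. So $F(r)=r^{m-2}\max_{k\le r}|g^k|$ is approximable for $m\geq2$.
\end{rem}

\begin{rem}
Among computable non-decreasing functions of at most exponential growth, the theorem omits only those for which $\liminf F(r)/\log\log r=0$ and $\limsup F(r)/r=\infty$ both hold. We do not know whether these occur. We also do not treat divergence functions $f$ for which $f(r)/r$ is not monotone.
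\end{rem}

\section{Algebraic and geometric properties of the groups}\label{sec:groups}

\subsection{Groups with named central elements}
The input to our construction is a list of elements of an abelian group, together with the word lengths that they are to receive.

\begin{defn}[Naming]
A \emph{naming} consists of an abelian group $\Lambda$, an automorphism $\sigma$ of $\Lambda$, and a sequence of pairs $(y_i,R_i)\in\Lambda\times\N$ such that:
\begin{enumerate}
\item[(N1)] $i\mapsto R_i$ is computable, and for every $m$ at most $C^m$ indices have $R_i\le m$;
\item[(N2)] the integral linear relations among the $y_i$ and $\sigma y_i$ form a recursively enumerable set.
\end{enumerate}
We say that $y_i$ is \emph{named at cost} $R_i$. Let $Z^-$ be the subgroup generated by the $y_i$, and let $Z=Z^-+\sigma Z^-$. We write $Z$ additively, except when its elements are multiplied by other group elements.
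\end{defn}

Fix a naming and an integer $\lambda\geq1$ with $2^\lambda\ge C$. Going through the indices in order, assign to $i$ the first unused positive word $\omega_i$ of length $\lambda R_i$ in two letters. This is possible by (N1). Let $X=\{\xi_1,\xi_1',\dots,\xi_{13},\xi_{13}'\}$, and put
\[
w_i=\omega_i(\xi_1,\xi_1')\cdots\omega_i(\xi_{13},\xi_{13}'),\qquad Q=\langle X\mid w_1,w_2,\dots\rangle=\Fr(X)/N.
\]
A subword of the cyclic word $w_i$ that is longer than $2|\omega_i|$ contains one of the thirteen factors together with a letter on each side. It therefore determines $i$ and its own position. So the presentation satisfies $C'(1/6)$, and no relator is a proper power. We use two standard consequences; see \cite[Chapters~III and~V]{LS} and \cite[\S31]{OlBook}.
\begin{enumerate}
\item[(Q1)] By Dehn's algorithm, a word of length $n$ that is trivial in $Q$ is a product of at most $n$ conjugates of relators $w_i^{\pm1}$. Each has length less than $2n$, so $R_i\le n$.
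\item[(Q2)] By asphericity, $N/[\Fr(X),N]$ is free abelian with basis $\{w_i\}$.
\end{enumerate}

Take six copies $X_1,\dots,X_6$ of $X$. Let $E$ be generated by these alphabets and by $Z$, subject to the following relations: $Z$ is central, letters from different alphabets commute, and
\[
w_i(X_p)=y_i\ \text{ for odd }p,\qquad w_i(X_p)=\sigma y_i\ \text{ for even }p.
\]
By (Q2), these formulas define a homomorphism from $(N/[\Fr(X),N])^6$ to $Z$, and $E$ is the corresponding pushout of $(\Fr(X)/[\Fr(X),N])^6$. Hence $Z$ embeds in $E$, and $E/Z=Q^6$. The six alphabets generate $E$, and $E$ is recursively presented by (N2).

Put $A^-=\langle X_1\rangle$ and $A^+=\langle X_2\rangle$. If a word $v$ is trivial in $Q$, then $v(X_1)\in Z^-$ and $v(X_2)=\sigma v(X_1)$. So changing the alphabet defines an isomorphism $\psi\colon A^-\to A^+$, and
\begin{equation}\label{eq:A}
A^-\cap Z=Z^-,\qquad \psi|_{Z^-}=\sigma|_{Z^-},\qquad A^+\cap A^-Z=\sigma Z^-.
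\end{equation}

Next we pass to finitely presented groups. The subgroups $E_k=\langle X_{2k-1},X_{2k}\rangle$, for $k=1,2,3$, commute with one another, and each contains $Z$. For $k\in\{2,3\}$, let $\Fr_k$ be the free group on the four alphabets of $E_1$ and $E_k$, and let $N_k$ be the kernel of $\Fr_k\to E$. The double $L_k=\Fr_k*_{N_k}\Fr_k$ is finitely generated and recursively presented. Let $\varphi_k\colon L_k\to E$ be the natural map on the first factor and the trivial map on the second.

Ol'shanskii \cite{Ol} proved that every finitely generated recursively presented group is an undistorted subgroup of a finitely presented group. Let $H$ be such a group for $L_2\times L_3$.

\begin{defn}[The groups $V$ and $\Gamma$]
Let $U=H\times E\times\Z^2$, and put
\begin{align*}
V&=\langle U,s_2,s_3\mid s_k^{-1}ls_k=l\varphi_k(l)\ (l\in L_k),\ \ [s_k,E_{5-k}\times\Z^2]=1\rangle,\\
\Gamma&=\langle V,t\mid t^{-1}gt=\psi(g)\ (g\in A^-)\rangle.
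\end{align*}
The generating set $S_V$ of $V$ consists of a finite generating set of $H$, the six alphabets, a basis of $\Z^2$, and $s_2,s_3$.
\end{defn}

Since $\varphi_k(L_k)$ commutes with $E_{5-k}$, the relations for $s_k$ define an injective homomorphism on $L_k\times E_{5-k}\times\Z^2$. Thus $V$ and $\Gamma$ are multiple HNN extensions of $U$. The subgroup $\Z^2$ is a direct factor of $V$. An element named at cost $R$ has length at most $13\lambda R$ in $V$.

\begin{lem}
The groups $V$ and $\Gamma$ are finitely presented, and $Z$ is central in $V$.
\end{lem}

\begin{proof}
The subgroup $Z$ is central in $U$ and lies in $E_{5-k}$, so it is central in $V$.

Let $V'$ be generated by $S_V$, with the following finitely many relations. Take a finite presentation of $H$, the relations of $\Z^2$, and the commutators between generators belonging to different members of the list $H,X_1,\dots,X_6,\Z^2$. Add the relations for $s_k$ on finite generating sets of $L_k$ and $E_{5-k}\times\Z^2$. To see that $V'=V$, it is enough to check that the relations of $E$ hold in $V'$.

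Let $v\in N_k$, and let $v',v''$ be its copies in the two factors of $L_k$. These are equal in $H$. Conjugating them by $s_k$ letter by letter gives $v'v=v''$, where $v$ is read in the four alphabets. Hence $v=1$ in $V'$. The relations in $N_2$ and $N_3$ say, among other things, that $w_i(X_p)$ commutes with $X_p$ and depends only on $i$ and the parity of $p$. They also say that the $w_i(X_1)$ and $w_i(X_2)$ satisfy all linear relations among the $y_i$ and $\sigma y_i$. Together with the commutators, these relations present $E$.

Finally, $\Gamma$ is an HNN extension of $V$ over a finitely generated subgroup.
\end{proof}

The next lemma is the source of our lower bounds on length. The number of letters $t^{\pm1}$ does not enter the estimates.

\begin{lem}\label{lem:length}
There is a constant $M\ge1$ with the following property. Let $g\in E$ be a product, in some order, of $\ell$ letters of $S_V^{\pm1}$, any number of letters $t^{\pm1}$, and elements $z_1,\dots,z_n$ of $Z$. Write $g=v_1\cdots v_6z$, where $v_p$ is a word in $X_p$ that is geodesic in $Q$ and $z\in Z$. Then $|v_p|\le M\ell$ for all $p$, and
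\[
z=\sigma^{m_1}z_1+\dots+\sigma^{m_n}z_n+\zeta,
\]
where the $m_i$ are integers and $\zeta$ is a sum of at most $M\ell^2$ terms $\pm\sigma^my_i$ with $R_i\le M\ell$.
\end{lem}

\begin{proof}
Since $L_k$ is undistorted in $H$, there is $M_0\ge1$ such that each $\varphi_k(l)$ is represented by a word of length at most $M_0|l|_H$ in the four alphabets of $E_1$ and $E_k$.

A \emph{block} is a formal product $\kappa u_1\cdots u_6\mu y$, where $\kappa$ is a word in the generators of $H$, each $u_p$ is a word in $X_p$, $\mu\in\Z^2$ and $y\in Z$. Regard the given product as a sequence of blocks and stable letters. Neighboring blocks are merged entry by entry. The \emph{weight} of a block is the number of original letters of $S_V^{\pm1}$ that have been merged into it. We will remove the stable letters while ensuring that a block of weight $m$ satisfies $|\kappa|\le m$ and $|u_p|\le M_0m$.

To \emph{absorb} a word $u_p$ that is trivial in $Q$ is to delete it and add its value to $y$. By (Q1), this adds at most $|u_p|$ terms $\pm y_i$ or $\pm\sigma y_i$, each with $R_i\le|u_p|$.

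As long as stable letters remain, Britton's lemma supplies a pinch around some block $D$. We remove it as follows.
\begin{enumerate}
\item For $t^{-1}Dt$ with $D\in A^-$, the words $u_2,\dots,u_6$ are trivial in $Q$. Absorb them. Now $y\in A^-\cap Z=Z^-$. Move $u_1$ to the alphabet $X_2$ and replace $y$ by $\sigma y$. A pinch $tDt^{-1}$ is treated symmetrically.
\item For $s_k^{-1}Ds_k$, the word $\kappa$ represents some $l\in L_k$, and the four words belonging to $E_1$ and $E_k$ are trivial in $Q$. Absorb them. In their place put words for $\varphi_k(l)$, of total length at most $M_0|\kappa|$.
\item For $s_kDs_k^{-1}$, the word $\kappa$ again represents some $l\in L_k$. Prefix those four words with words for $\varphi_k(l)^{-1}$, of total length at most $M_0|\kappa|$. They become trivial in $Q$. Absorb them.
\end{enumerate}
Each move preserves the element represented and the bounds on $|\kappa|$ and $|u_p|$.

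We end with a single block. Its word $u_p$ equals $v_p$ in $Q$, so $|v_p|\le M_0\ell$. Prefix each $u_p$ with $v_p^{-1}$ and absorb the result. The central entry is then $z$.

Every absorbed word has length at most $2M_0\ell$. There are at most $\ell/2$ moves of types (2) and (3). So the total number of letters absorbed is at most $\ell+M_0\ell^2/2+6M_0\ell$. Take $M=8M_0$.
\end{proof}

\subsection{The groups of the Main Theorem}
Replacing $F(r)$ by $\min\{F(r),r\}$ in case (a), or by $\max\{F(r),r\}$ in case (b), changes it by a bounded factor and keeps it approximable. We therefore assume that $F(r)\le r$ in case (a) and that $F(r)\ge r$ in case (b).

\begin{defn}[The group in case (a)]\label{def:a}
For each $j\ge0$, run the guessing procedure for $F(2^j)$, rounding the guesses to integers in $[1,2^j]$. For the first guess, and again at each change, open a new \emph{belt}: a free module $(\Z/2)[\sigma^{\pm1}]e$ of rank one. If the current guess is $f$, put $k=2\lceil2^j/f\rceil$ and name every element of the span of $e,\sigma e,\dots,\sigma^ke$ at cost $2^j$. When the guess changes, \emph{cancel} this belt by setting $e=0$.

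Exactly one belt survives for each $j$. Denote its generator by $e_j$. Its value of $k$ is
\[
k_j=2\lceil2^j/F(2^j)\rceil.
\]
Let $\Lambda$ be the direct sum of the surviving belts. Let $G$ be the group $\Gamma$ of this naming, generated by $S_V\cup\{t\}$.
\end{defn}

There are $2^{O(2^j)}$ names of cost $2^j$, so (N1) holds. A linear relation is true exactly when every belt in which it is not formally zero is eventually cancelled, so (N2) holds. We call the coordinate of an element in the $j$th surviving belt its \emph{$j$--component}.

\begin{lem}\label{lem:slide}
In case (a), $|\sigma^pe_j|\ge2^j/M$ for $0\le p\le k_j$. If $z=\sigma^{k_j/2}e_j$, and $g$ is a word of length at most $k_j/2$ with $t$--exponent sum $q$, then $g^{-1}zg=\sigma^qz$.
\end{lem}

\begin{proof}
Only names of cost $2^j$ have a non-zero $j$--component, so the first claim follows from Lemma~\ref{lem:length}. For the second, conjugate letter by letter. Letters of $S_V$ centralize $Z$, and $t^{-1}(\sigma^pe_j)t=\sigma^{p+1}e_j$ for $0\le p<k_j$.
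\end{proof}

In the other two cases, we attach groups that distort $t$ and a second element $t'$ exponentially. For $j\ge1$ put
\[
r_j=16^j,\qquad n_j=2^{r_j},\qquad n_j'=n_j^4,\qquad k_j=n_j+n_j',\qquad f_j=F(r_j).
\]

\begin{defn}[The group in cases (b) and (c)]\label{def:bc}
Let $\Lambda$ be the free $\Z[\sigma^{\pm1}]$--module with basis $c,e_1,e_2,\dots$. Name $c$ at cost $1$. The $j$th belt consists of elements $e_{j,p}$, for $0\le p\le k_j$, where $e_{j,0}=e_j$.
\begin{itemize}
\item In case (b), put $e_{j,p}=\sigma^pe_j$ and name these elements at cost $f_j$. As $f_j$ is only guessed, we proceed as in Definition~\ref{def:a}. We round the guesses to integers that are at least $r_j$, open a belt for each, and cancel it when the guess changes.
\item In case (c), put
\[
e_{j,p+1}=\begin{cases}\sigma e_{j,p}+c&\text{if }p<n_j,\\ \sigma e_{j,p}-c&\text{if }p\ge n_j.\end{cases}
\]
Name the two ends $e_{j,0}$ and $e_{j,k_j}$ at cost $f_j$. Name the other $e_{j,p}$ at cost $\max\{f_j,r_j\}$.
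\end{itemize}
Let $V<\Gamma$ be the groups of this naming, and put $t'=tc$.

Now consider two namings of $\Z$, with $\sigma$ the identity. In both, each $q\ge1$ is named at cost $\lfloor\log_2q\rfloor+1$. In case (c), we also name each $n_j'$ at cost $f_j$ in the first naming, and each $n_j$ at cost $f_j$ in the second. Let $P$ and $P'$ be the groups that play the role of $V$ for these two namings. Identify the generator of the named central copy of $\Z$ with $t$ in $P$, and with $t'$ in $P'$. Put
\[
G=P*_{\langle t\rangle}\Gamma*_{\langle t'\rangle}P',
\]
with generating set $S_V\cup S_P\cup S_{P'}$. Let $M$ be a constant as in Lemma~\ref{lem:length} for all three namings.
\end{defn}

For each $j$, apart from the names of cost $f_j$ in case (c), there are $2^{O(r_j)}$ names, and they cost at least $r_j$. In case (c) we have $f_j\ge\eps\log j$, so at most $C^m$ indices $j$ have $f_j\le m$. This proves (N1), and (N2) holds as before. The group $G$ is finitely presented. By construction,
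\begin{equation}\label{eq:log}
|t^q|_P\le C\log(|q|+2),\qquad |t'^q|_{P'}\le C\log(|q|+2).
\end{equation}
The \emph{$j$--component} of an element of $\Lambda$ is now its coordinate in $\Z[\sigma^{\pm1}]e_j$. The $j$--component of $e_{j,p}$ is $\sigma^pe_j$.

\begin{lem}\label{lem:project}
In cases (b) and (c), the following hold.
\begin{enumerate}
\item Along an edge path in the Cayley graph of $G$, successive vertices that lie in $\Gamma$ differ on the right by a letter of $S_V^{\pm1}$, a power of $t$, or a power of $t'$.
\item Suppose that $y\in Z$ is a product of at most $\ell$ letters of $S_V^{\pm1}$ and any number of powers of $t$ and $t'$. If $y$ has a non-zero $j$--component, then $f_j\le M\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that a path leaves $x\in\Gamma$ along a generator of $P$. In the Bass--Serre tree of $G$, it can return to the vertex $\Gamma$ only through the vertex $xP$. So it returns at a point of $xP\cap\Gamma=x\langle t\rangle$. The same holds for $P'$, and (1) follows.

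For (2), expand $t'=tc$ and apply Lemma~\ref{lem:length}, with the letters $c^{\pm1}$ as the $z_i$. They do not contribute to the $j$--component, and every name that does contribute costs at least $f_j$.
\end{proof}

In case (c), the belts make a central element of $V$ close to both $\langle t\rangle$ and $\langle t'\rangle$. For $y\in Z^-$ we have $t^{-1}yt'=\sigma y+c$ and $t'^{-1}yt=\sigma y-c$. Writing $n=n_j$, $n'=n_j'$ and $z=e_{j,n}$, we obtain
\begin{equation}\label{eq:z}
z=t^{-n}\cdot e_{j,0}\cdot t'^{\,n}=t'^{\,n'}\cdot e_{j,k_j}\cdot t^{-n'}.
\end{equation}
In each product the last two factors are named at cost $f_j$. We need to know that $z$ is nevertheless long.

\begin{lem}\label{lem:long}
In case (c), for all large $j$, each of the five elements
\[
t^{-n},\qquad t^{-n}e_{j,0},\qquad z,\qquad t'^{\,n'}e_{j,k_j},\qquad t'^{\,n'}
\]
has length greater than $r_j/(2M)$ in $G$.
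\end{lem}

\begin{proof}
Let $\chi\colon\Lambda\to\Z$ be the $\sigma$--invariant homomorphism with $\chi(c)=1$ and $\chi(e_i)=0$ for all $i$. Then $\chi(z)=n$ and $\chi(e_{i,k_i})=n_i-n_i'$, and $|\chi(e_{i,p})|\le n_i'$ for all $p$.

We consider words in the generators of $G$ and in additional \emph{marked} letters $t^q$, $t'^q$ and $y\in Z$. Give the marked letters the following values in $\mathbb R/\Z$:
\[
\theta(t^q)=\frac q{2n},\qquad\theta(t'^q)=\frac q{2n'},\qquad\theta(y)=\chi(y)\Bigl(\frac1{2n'}-\frac1{2n}\Bigr).
\]
For a word $w$, let $\theta(w)$ be the sum of the values of its marked letters. Write $\|\cdot\|$ for the distance to $0$, and put $\eta=n^{-1/2}$.

\smallskip\noindent\emph{Claim 1. The elements $e_{j,0}$, $e_{j,k_j}$, $t'^{\,n}$, $t^{n'}$ satisfy $\|\theta\|\le\eta$. So does every element named at cost at most $r_j/2$ in one of the three namings.}

The bound holds whenever the exponent, or the value of $\chi$, is at most $n^{1/2}$ in absolute value. This covers $c$ and the integers $q<2^{r_j/2}$. It also covers all names with index $i<j$, since $n_i'\le n^{1/4}$. For $i\ge j$, the interior elements of the $i$th belt cost more than $r_j/2$. This leaves $e_{i,0}$, $e_{i,k_i}$, $t'^{\,n_i}$ and $t^{n_i'}$. If $i>j$, their values are zero, because $2n'$ divides $n_i$ and $n_i'$. If $i=j$, their values are $0$, $1/(2n^3)$, $1/(2n^3)$ and $0$, respectively.

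\smallskip\noindent\emph{Claim 2. If $w=1$ in $G$ and $w$ has $\ell\le r_j/(2M)$ unmarked letters, then $\|\theta(w)\|\le M\ell^2\eta$.}

First let $w$ be a word in $S_P^{\pm1}$ and powers of $t$. By Lemma~\ref{lem:length} for $P$, the total exponent of the marked letters is a signed sum of at most $M\ell^2$ integers named at cost at most $M\ell$. Now apply Claim~1. The same argument works for $P'$.

Next let $w$ be a word in $S_V^{\pm1}$ and marked letters. Let $q$ and $q'$ be the total exponents of $t$ and $t'$, and let $z_1,z_2,\dots$ be the marked letters from $Z$. The $t$--exponent homomorphism on $\Gamma$ gives $q+q'=0$. Expand $t'=tc$, apply Lemma~\ref{lem:length}, and then apply $\chi$. This gives $q'+\sum\chi(z_i)=-\chi(\zeta)$, with $\zeta$ as in that lemma. Therefore
\[
\theta(w)=\Bigl(q'+\sum\chi(z_i)\Bigr)\Bigl(\frac1{2n'}-\frac1{2n}\Bigr)=-\chi(\zeta)\Bigl(\frac1{2n'}-\frac1{2n}\Bigr),
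\]
and Claim~1 gives the bound.

In general, cut $w$ into syllables of these three kinds. Allowing empty syllables, we may assume that they alternate between $\Gamma$ and one of $P,P'$, beginning and ending with $\Gamma$. Suppose that there is more than one syllable. By the normal form theorem for trees of groups, some syllable lies between two syllables from the same vertex group and represents an element of the intervening edge group. Replace it by one marked letter and merge the three syllables. If it had $\ell_0$ unmarked letters, then by the cases already treated $\theta(w)$ changes by at most $M\ell_0^2\eta$. Since $\ell_0^2+(\ell-\ell_0)^2\le\ell^2$, Claim~2 follows by induction on the number of syllables.

\smallskip
Suppose now that one of the five elements $g$ has length $\ell\le r_j/(2M)$. By \eqref{eq:z}, $z$ is the product of $g$ and at most two marked letters, each with $\|\theta\|\le\eta$. Claim~2 then gives $\|\theta(z)\|\le(M\ell^2+2)\eta$. The right side tends to zero as $j\to\infty$, because $\eta=2^{-r_j/2}$. But $\theta(z)=1/(2n^3)-1/2$, a contradiction for large $j$.
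\end{proof}

The last lemma of this section applies in all three cases. It is a variant of the usual linear bound for the divergence of direct products.

\begin{lem}\label{lem:detour}
Let $W$ be $V$, or one of $P,P'$ in cases (b) and (c). Let $r\geq1$ be an integer. If $x$ and $y$ lie outside $B(1,r)$ and $x^{-1}y\in W$, then they are joined by a path of length at most $C|x^{-1}y|_W$ that avoids $B(1,r/4)$.
\end{lem}

\begin{proof}
Put $d=|x^{-1}y|_W$. If $d\le r/2$, a geodesic of the coset $xW$ will do. Assume that $d>r/2$.

The projection of $W$ to its factor $\Z^2$ extends to a homomorphism $h\colon G\to\Z^2$ that kills all other generators. Give $\Z^2$ the $\ell^1$ norm. Then $h$ is $1$--Lipschitz, and it is an isometry on each coset of this $\Z^2$. Choose $v\in\Z^2$ with $\|v\|\ge r$ and $\|v-h(x)\|\le r$. For $u\in\{x,y\}$, let $u^*$ be the point of $u\Z^2$ with $h(u^*)=v$. It is within $r+d$ of $u$.

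If $u\Z^2$ misses $B(1,r/4)$, go straight from $u$ to $u^*$. Otherwise some $u'\in u\Z^2$ has $\|h(u')\|<r/4$ and $\|h(u)-h(u')\|>3r/4$. Then $\|h(u)\|>r/2$. So we can go from $u$ to $u^*$ in $u\Z^2$ in $O(r+d)$ steps, keeping $\|h\|\ge r/4$.

Finally, join $x^*$ to $y^*$ by a geodesic word for $x^{-1}y$ with the letters from $\Z^2$ deleted. Along this path $h=v$. The whole path avoids $B(1,r/4)$ and has length $O(r+d)=O(d)$.
\end{proof}

\section{The divergence of $G$}

\subsection{The upper bound}
We push a geodesic off the ball by multiplying its vertices on the right by a long element $z\in Z$. In case (a), the path is repaired each time $z$ may have reached the end of its belt. In the other cases, it is repaired at each generator of $P$ or $P'$, using the following lemma.

\begin{lem}\label{lem:routes}
In cases (b) and (c), for each integer $r\ge1$ there are $z\in Z$, $\tau\in\langle t\rangle$ and $\tau'\in\langle t'\rangle$, all of length at least $2r$, with the following properties. First, $|z|_V\le C(r+F(Cr))$. Second, whenever $|x|\le r$, the point $xz$ is joined to $x\tau$ and to $x\tau'$ by paths of length at most $CF(Cr)$ that avoid $B(1,r/4)$.
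\end{lem}

\begin{proof}
\emph{Case (b).} Choose the least $j$ such that $r_j\ge2Mr$ and $n_j$ exceeds the number of elements of $B(1,2r)$. Then $r_j\le Cr$. Some $\tau=t^q$ with $1\le q\le n_j$ has length at least $2r$. Put $z=e_j$. By Lemma~\ref{lem:project}, both $z$ and $z\tau$ have length at least $f_j/M\ge2r$. Moreover $z\tau=\tau e_{j,q}$.

The points $xz$ and $xz\tau$ lie in a coset of $P$, at distance $O(r_j)=O(f_j)$ in that coset by \eqref{eq:log}. The points $x\tau e_{j,q}$ and $x\tau$ lie in a coset of $V$, at distance $O(f_j)$ in that coset. All these points are outside $B(1,r)$. Apply Lemma~\ref{lem:detour} twice. Since $c$ is central in $V$, conjugation by $t'$ also acts as $\sigma$ on $Z^-$, so the same argument gives $\tau'$.

\emph{Case (c).} Choose the least $j$ for which Lemma~\ref{lem:long} applies and $r_j\ge4Mr$. With the notation of \eqref{eq:z}, put $\tau=t^{-n}$ and $\tau'=t'^{\,n'}$. The five points
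\[
x\tau,\qquad x\tau e_{j,0},\qquad xz,\qquad x\tau'e_{j,k_j},\qquad x\tau'
\]
are outside $B(1,r)$. Consecutive ones lie in a coset of $V$, $P'$, $P$ and $V$, respectively, at distance $O(f_j)$ in that coset. Apply Lemma~\ref{lem:detour} to each pair. Finally, $z$ is named at cost $\max\{f_j,r_j\}$.
\end{proof}

\begin{prop}\label{prop:upper}
For each integer $r\ge1$, any two points of $S(1,r)$ are joined by a path of length at most $CrF(Cr)$ that avoids $B(1,r/4)$. In particular, $G$ is one-ended.
\end{prop}

\begin{proof}
Let $1=x_0,x_1,\dots,x_r=x$ be a geodesic. It suffices to join $x$ to an element $z\in Z$ that depends only on $r$. In every case we will have $|z|\ge2r$ and $|z|_V\le C(r+F(Cr))$. Lemma~\ref{lem:detour} then joins $x$ to $xz$, and it remains to join $x_0z$ to $x_rz$.

\emph{Case (a).} Choose the least $j$ with $2^j\ge2Mr$, and put $z=\sigma^{k_j/2}e_j$. Cut the geodesic into at most $2r/k_j+1$ segments, each of length at most $k_j/2$. Consider one of them, from $x_i$ to $x_{i'}$, and read its label starting at $x_iz$. By Lemma~\ref{lem:slide}, each vertex of the resulting path has the form $x_m\sigma^pe_j$ with $0\le p\le k_j$, and so lies outside $B(1,r)$. By Lemma~\ref{lem:detour}, its endpoint is joined to $x_{i'}z$ in $O(2^j)$ steps. The total length is
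\[
O\bigl(r+2^j(2r/k_j+1)\bigr)=O\bigl(rF(2^j)\bigr),
\]
and $2^j\le4Mr$.

\emph{Cases (b) and (c).} Take $z,\tau,\tau'$ from Lemma~\ref{lem:routes}, and let $x_{i+1}=x_is$. If $s\in S_V^{\pm1}$, then $s$ commutes with $z$, so $x_iz$ and $x_{i+1}z$ are adjacent. If $s\in S_P^{\pm1}$, then $s$ commutes with $\tau$. In this case go from $x_iz$ to $x_i\tau$, along an edge to $x_{i+1}\tau$, and on to $x_{i+1}z$. For generators of $P'$, use $\tau'$. Each of the $r$ steps has length $O(F(Cr))$.

For the last statement, note that every unbounded component of the complement of $B(1,r)$ meets $S(1,4r)$. By what we have proved, there is only one such component.
\end{proof}

\subsection{The lower bound}

\subsubsection{Lower bound strategy}
In case (a), a detour around the axis of $t$ crosses about $r$ walls. It can cross many of them cheaply only by following a belt, and entering a belt of cost $R$ pays for only about $R/F(R)$ walls.

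In cases (b) and (c), a detour crosses about $r$ cosets of $\langle t\rangle$. Since $t$ is exponentially distorted, passing from one of these cosets to the next means covering an exponentially long part of the axis of $t$ in the Bass--Serre tree of $\Gamma$. This takes either very many steps or a long belt, and long belts are expensive.

\subsubsection{Lower bound details}

\begin{defn}[The geodesic $\beta$]\label{def:beta}
In case (a), put $\beta(m)=t^m$. In cases (b) and (c), let $a$ and $b$ be basis elements of the factors $\Z^2$ of $P$ and $V$, respectively. Put $\beta(2m)=(ab)^m$ and $\beta(2m+1)=(ab)^ma$.
\end{defn}

There is a homomorphism $G\to\Z$ that sends the letters of $\beta$ to $1$ and all other generators to $0$. So $\beta$ is a geodesic.

\begin{lem}\label{lem:cross}
In cases (b) and (c), let $r$ be large. Suppose that an edge path of length $\ell$ runs from $\langle t\rangle$ to $b\langle t\rangle$, avoids $B(1,r/2)$, and meets $\langle t\rangle$ only at its initial vertex. Then $\ell\ge\eps F(\eps r)$.
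\end{lem}

\begin{proof}
Let $t^m$ be the initial vertex. By \eqref{eq:log}, $|m|\ge2^{\eps r}$. If $\ell\ge|m|^{1/2}$, we are done after decreasing $\eps$, because $F$ is at most exponential. Assume that $\ell<|m|^{1/2}$.

Let $T$ be the Bass--Serre tree of $\Gamma$ as an HNN extension of $V$. The axis $\mathcal A$ of $t$ has vertices $t^iV$. For $x\in\Gamma$, let $\pi(x)$ be the integer $i$ for which $t^iV$ is the vertex of $\mathcal A$ nearest to $xV$. Since $b\notin A^-\cup A^+$, the line $b\mathcal A$ meets $\mathcal A$ only in the vertex $V$. Hence $\pi$ equals $m$ at the start of the path and $0$ at its end.

Consider the successive vertices of the path that lie in $\Gamma$, as in Lemma~\ref{lem:project}(1). Letters of $S_V$ do not change $\pi$. So some step from $x$ to $xu^q$, with $u\in\{t,t'\}$, changes $\pi$ by an amount
\[
k\ge|m|/\ell>|m|^{1/2}\ge4.
\]
Write $u=tc^\delta$ with $\delta\in\{0,1\}$. If $\delta=0$, then $x\notin\langle t\rangle$, since the path does not return to $\langle t\rangle$.

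The line with vertices $xu^iV$ shares $k$ consecutive edges with $\mathcal A$. The $t$--exponent sum increases with $i$ along both lines. So there are integers $i_0$ and $i_1$ such that
\[
g_i=t^{-i_0-i}\,x\,u^{i_1+i}\in V\qquad(0\le i\le k).
\]
We have $g_{i+1}=t^{-1}g_itc^\delta$. By Britton's lemma, $g_i\in A^-$ and $g_{i+1}=\psi(g_i)c^\delta$ for $i<k$. For $i\le k-2$ it follows that $\psi(g_i)\in A^+\cap A^-Z$. By \eqref{eq:A}, we conclude that
\[
g_i\in Z^-\quad\text{and}\quad g_{i+1}=\sigma g_i+\delta c\qquad(0\le i\le k-2).
\]

We claim that $g_0$ has a non-zero $j$--component for some $j$. If not, the same is true of $g_1$ and $g_2$. The group $Z^-$ is generated by $c$ and the $e_{j,p}$, and the $e_{j,p}$ are independent modulo $\Z[\sigma^{\pm1}]c$. Hence $g_0,g_1,g_2\in\Z c$. The two equations $g_{i+1}=\sigma g_i+\delta c$, for $i=0,1$, then force $g_0=g_1=0$ and $\delta=0$. This gives $x\in\langle t\rangle$, a contradiction.

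Fix such a $j$. The $j$--component of $g_{k-2}$ is $\sigma^{k-2}$ times that of $g_0$. Both lie in the span of $e_j,\dots,\sigma^{k_j}e_j$. Therefore $k\le k_j+2\le2^{5r_j}$, and so $r_j\ge\eps r$ for a suitable $\eps$. On the other hand, $g_0=t^{-i_0}xu^{i_1}$ is a product of at most $\ell$ letters of $S_V^{\pm1}$ and powers of $t$ and $t'$. By Lemma~\ref{lem:project}(2),
\[
M\ell\ge f_j=F(r_j)\ge F(\eps r).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:lower}
For all large $r$ and all integers $N\ge r$, every path $\gamma$ from $\beta(-N)$ to $\beta(N)$ that avoids $B(1,r)$ has length at least $\eps rF(\eps r)$.
\end{prop}

\begin{proof}
We may assume that $\gamma$ is an edge path.

\emph{Case (a).} The $i$th \emph{wall} is the set of edges from $t^ig$ to $t^igt=t^{i+1}\psi(g)$, with $g\in A^-$. It corresponds to an edge of the axis of $t$ in the Bass--Serre tree. So $\gamma$ crosses the walls with $-N\le i<N$, and the first crossings occur in order. Let $t^ig_i$ be the initial vertex of the first crossing of the $i$th wall, and put $g_{-N-1}=1$. Let $\ell_i$ be the length of the subpath of $\gamma$ from $t^i\psi(g_{i-1})$ to $t^ig_i$ that lies between these crossings. Then $\sum\ell_i\le|\gamma|$.

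Write $g_i=v_iz_i$, where $v_i$ is a word in $X_1$ that is geodesic in $Q$ and $z_i\in Z^-$. Apply Lemma~\ref{lem:length} to $\psi(g_{i-1})^{-1}g_i$. It gives $|v_i|\le M\ell_i$, and it shows that
\begin{equation}\label{eq:persist}
z_i\text{ and }\sigma z_{i-1}\text{ have the same $j$--component whenever }2^j>M\ell_i.
\end{equation}

Put $\eps_0=1/(104\lambda)$. We claim that for each integer $i\in[0,r/2]$ there is $i'\le i$ with
\begin{equation}\label{eq:charge}
i-i'+1\le 5M\ell_{i'}/F(\eps_0r).
\end{equation}
Note that $|g_i|\ge r/2$. If $|v_i|\ge r/4$, then $M\ell_i\ge r/4\ge F(\eps_0r)$, and we take $i'=i$.

Otherwise $|z_i|\ge r/4$. The $j$--component of an element of $Z^-$ is itself named at cost $2^j$, so it has length at most $13\lambda2^j$. Summing a geometric series, we see that $z_i$ has a non-zero $j$--component for some $j$ with $2^j\ge\eps_0r$. We assert that some $i'\geq-N$ with $i-k_j\le i'\le i$ satisfies $M\ell_{i'}\ge2^j$. If not, \eqref{eq:persist} identifies this component with a shift of that of $z_{-N-1}=0$, or with that of $\sigma^{k_j+1}z_{i-k_j-1}$. Both are impossible, since $j$--components of elements of $Z^-$ lie in the span of $e_j,\dots,\sigma^{k_j}e_j$. For this $i'$,
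\[
i-i'+1\le k_j+1\le5\cdot2^j/F(2^j)\le5M\ell_{i'}/F(\eps_0r),
\]
which proves the claim.

By \eqref{eq:charge}, a given $i'$ serves at most $5M\ell_{i'}/F(\eps_0r)$ values of $i$. Summing over $i'$ gives $r/2\le5M|\gamma|/F(\eps_0r)$.

\emph{Cases (b) and (c).} Put $g=ab$. The cosets
\[
\dots,\ g^i\langle t\rangle,\ g^ia\langle t\rangle,\ g^{i+1}\langle t\rangle,\ \dots
\]
are the consecutive edges of a line in the Bass--Serre tree of $G$. For $0\le i\le r/4-1$, the path $\gamma$ must visit $g^ia\langle t\rangle$ and $g^{i+1}\langle t\rangle$, and all these first visits occur in order. Let $\gamma_i$ be the subpath that ends at the first visit to $g^{i+1}\langle t\rangle$ and begins at the last preceding visit to $g^ia\langle t\rangle$. These subpaths do not overlap. Since $|g^ia|\le r/2$, the translate $(g^ia)^{-1}\gamma_i$ satisfies the hypotheses of Lemma~\ref{lem:cross}. Hence $|\gamma|\ge(r/4-1)\,\eps F(\eps r)$.
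\end{proof}

\section{Geodesic divergence}\label{sec:geodesic}

The two bounds now determine the divergence of $\beta$ and of $G$ together. The following proposition completes the proof of the Main Theorem.

\begin{prop}
We have $\Div_\beta\sim rF(r)$, and $\delta_\rho\sim rF(r)$ for every $\rho\le1/8$.
\end{prop}

\begin{proof}
Let $r$ be large and put $N=\lceil r\rceil$. Follow $\beta$ from $\beta(\pm r)$ out to $\beta(\pm4N)$, and join these two points by Proposition~\ref{prop:upper}. The resulting path avoids $B(1,r)$, so $\Div_\beta(r)\le CrF(Cr)$. Similarly, two points of $S(1,r)$ can be moved inward to $S(1,\lfloor r\rfloor)$ and then joined outside $B(1,\lfloor r\rfloor/4)$. So all distances in the definition of $\delta_\rho(r)$ are finite for $\rho\le1/8$, and $\delta_\rho(r)\le CrF(Cr)$.

Conversely, let $\rho\in(0,1]$, and take a path from $\beta(-r)$ to $\beta(r)$ that avoids $B(1,\rho r)$. Extend it along $\beta$ to $\beta(\pm N)$. By Proposition~\ref{prop:lower}, the original path has length at least $\eps\rho rF(\eps\rho r)-2$. Taking $\rho=1$ gives $rF(r)\preceq\Div_\beta$. Taking $\rho\le1/8$ gives $rF(r)\preceq\delta_\rho$.
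\end{proof}

\end{document}
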